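\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\let\e=\varepsilon
\let\p=\partial
\let\O=\Omega
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{The ghost effect for the Boltzmann equation with large wall temperature variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
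We consider the steady hard-sphere Boltzmann equation with diffuse reflection in a smooth bounded domain of $\R^3$, convex or not, and let the Knudsen number $\e$ tend to zero at fixed wall temperature. The expected limit is the ghost-effect system, whose derivation was known for nearly constant wall temperature. We prove that every nondegenerate solution of this system is a limit of nonnegative Boltzmann solutions, with no restriction on the temperature ratio, the temperature gradient or the size of the flow. The convergence is uniform up to the wall with rate $\e|\log\e|^{1/2}$, and we identify the next term of the expansion. The hypothesis is verified on an open set of domains and wall data that contains arbitrarily large temperature ratios.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}

The curvature of a wall acts on a kinetic boundary layer through a velocity derivative, which is unbounded near the grazing set. For this reason the regularity of the layer limits how far a small Knudsen number expansion can be justified \cite{WG,EGKM2}. For the half-space problem with phase transition, Chen \cite{Chen} controlled the normal derivative by a kinetic weight and deduced a $W^{1,p}$ estimate for $p<2$. We take up one of the hydrodynamic limits that motivate such estimates: a gas in a vessel whose wall temperature varies by an amount of order one.

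Let $\O\subset\R^3$ be bounded, connected and smooth, and let $d(x)$ be the distance to $\p\O$. Near the wall, $y=y(x)$ is the closest boundary point, $n=\nabla d$ is the \emph{inward} normal, $v_n=v\cdot n$, and the subscript $\tau$ denotes the tangential part. The problem is
\begin{equation}\label{BE}
\begin{cases}
v\cdot\nabla_xF=\e^{-1}Q(F,F)&\text{in }\O\times\R^3,\\
\cD F:=F-M_w\,z[F]=0&\text{for }x\in\p\O,\ v_n>0,
\end{cases}
\qquad \iint|v|^2F\dd v\dd x=3|\O|.
\end{equation}
The last condition sets the mean pressure equal to one. Here
\begin{gather*}
Q(F,G)=\frac12\iint|(v-v_*)\cdot\omega|\,(F'G'_*+G'F'_*-FG_*-GF_*)\dd\omega\dd v_*=Q^+-Q^-,\\
z[F]=\int_{v_n<0}F|v_n|\dd v,\qquad M_w=\frac1{2\pi T_w^2}\exp\Big(-\frac{|v-\e u_w|^2}{2T_w}\Big).
\end{gather*}
The wall temperature $T_w>0$ and the tangential field $u_w$ are smooth and independent of $\e$.

Formally, $F$ tends to the Maxwellian of unit pressure
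\[
M=M[T]=T^{-1}(2\pi T)^{-3/2}e^{-|v|^2/2T},
\]
and its mass flux is $\e j+o(\e)$. The fields $W=(T,j,p)$ solve the system of Kogan--Galkin--Fridlender and Sone \cite{KGF,SATSB,Sone}:
\begin{equation}\label{ghost}
\begin{cases}
\dv j=0,\qquad \tfrac52\,j\cdot\nabla T=\dv(\kappa\nabla T),\\
\nabla p+\dv\big[Tj\otimes j-2\lambda D(Tj)+k_1T\nabla^2T+k_2\nabla T\otimes\nabla T\big]^\circ=0,
\end{cases}
\end{equation}
\begin{equation}\label{creep}
T=T_w,\qquad Tj=u_w+k_c\sqrt{T_w}\,\nabla_\tau T_w\qquad\text{on }\p\O.
\end{equation}
Here $D$ is the symmetric gradient and $[\cdot]^\circ$ is the traceless part. The conductivity $\kappa$ and the viscosity $\lambda$ are positive multiples of $\sqrt T$, and $k_1,k_2,k_c$ are constants of the gas. The flow vanishes in the limit, yet it enters the equation for the limiting temperature. This is Sone's ghost effect.

When $T_w-1=O(\e)$, the limit is the incompressible Navier--Stokes--Fourier system, which was justified for small data in \cite{EGKM2}. Variations independent of $\e$ were treated in a slab in \cite{ELM}. The derivation of \eqref{ghost}--\eqref{creep} in a general domain is due to Esposito, Guo, Marra and Wu \cite{EGMW}, and this is the closest earlier work. For $u_w=0$ and $T_w$ close to a constant in $W^{4,\infty}$, they obtain $L^2$ errors $O(\e)$ for $F$ and $O(\e^{3/2})$ for the mass flux. Smallness lets them absorb the terms containing $\nabla T$. It also provides a constant $T_M$ with $T_M<T<2T_M$ for their $L^\infty$ estimate. To our knowledge the limit has remained open without this smallness.

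\subsection{Main result}

\begin{definition}\label{def:nd}
A smooth solution $W_0=(T_0,j_0,p_0)$ of \eqref{ghost}--\eqref{creep} with $T_0>0$ is \emph{nondegenerate} if the linearization of \eqref{ghost} at $W_0$, with zero boundary values for the variations of $T$ and $j$, has no smooth solutions other than constant pressures.
\end{definition}

We write $\ell=|\log\e|$ and $T_*=2\max T_0$. We let $\chi$ be a smooth cutoff, equal to $1$ near $0$ and supported in $[0,d_0)$ with $d_0$ small.

\begin{theorem}\label{thm:main}
Let $W_0$ be a nondegenerate solution of \eqref{ghost}--\eqref{creep}. There are $\e_0,C>0$ such that for $0<\e<\e_0$ problem \eqref{BE} has a solution $F^\e\ge0$ with
\begin{equation}\label{res1}
|F^\e-M[T_0]|\le C\e\,\ell^{1/2}e^{-|v|^2/4T_*}\qquad\text{a.e. in }\O\times\R^3.
\end{equation}
Moreover,
\begin{align}
\Big\|e^{|v|^2/4T_*}\big(F^\e-M[T_0+\e T_1]-\e F_1[W_0]\big)\Big\|_{L^2(\O\times\R^3)}&\le C\e^{3/2}\ell^{1/2},\label{res2}\\
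\Big\|\frac1\e\int vF^\e\dd v-j_0-\chi(d)\,j^K\Big(y,\frac d\e\Big)-\e j_1\Big\|_{L^2(\O)}&\le C\e^{3/2}\ell^{1/2}.\label{res3}
\end{align}
Here $F_1$ is the Chapman--Enskog term in \eqref{CE}, and $j^K(y,\eta)$ is the mass flux of the Knudsen layer, which decays exponentially in $\eta$. The fields $(T_1,j_1)$ solve the linearization of \eqref{ghost} with the temperature jump \eqref{jump} and the second-order slip condition \eqref{slip2}. The solution is unique in the neighbourhood \eqref{ball}.
\end{theorem}

The next theorem shows that the hypothesis holds far from equilibrium.

\begin{theorem}\label{thm:ex}
Let $\mathcal U$ be the set of $(\O,T_w,u_w)$ for which \eqref{ghost}--\eqref{creep} has a nondegenerate solution.
\begin{enumerate}
\item[(i)] $\mathcal U$ is open under smooth perturbations of the domain and the data. It contains $(\O,\mathrm{const},0)$ for every $\O$.
\item[(ii)] Let $\O=\{r_1<|x|<r_2\}$ and $u_w=0$, with $T_w=t$ on the inner sphere and $T_w=1$ on the outer one. Then $(\O,T_w,0)\in\mathcal U$ for all $t$ outside a discrete subset of $(0,\infty)$.
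\end{enumerate}
\end{theorem}

\begin{remark}
By (i), Theorem \ref{thm:main} covers nearly constant wall temperatures in every smooth domain, with better rates than \cite{EGMW}, although that paper requires less boundary regularity. By (i) and (ii), it also covers open sets of non-symmetric configurations with arbitrarily large temperature ratio. On the wall,
\[
T_w\,j_0\cdot\nabla T_0=u_w\cdot\nabla_\tau T_w+k_c\sqrt{T_w}\,|\nabla_\tau T_w|^2,
\]
and this can be made nonzero within each of these open sets. The limiting temperature then does not solve the heat conduction equation.
\end{remark}

\begin{remark}
We do not prove that \eqref{ghost}--\eqref{creep} is solvable for all wall data, and we do not treat degenerate solutions. No dynamical stability of $W_0$ is assumed.
\end{remark}

\subsection{Difficulty and main idea}\

\textbf{1. Large velocities.} The linearized collision operator is coercive in $L^2(M^{-1})$, but transport produces a term of size $|v|^3$ in that space. Also, the Maxwellian of a hot wall does not belong to $L^2(M^{-1})$ at points less than half as hot. Instead of splitting the solution as in Caflisch \cite{Caf}, we replace $M$ by its maximum with an exponentially small multiple of a hotter Gaussian. This weight is log-convex in the energy, so the collision estimates and the spectral gap survive for every temperature ratio.

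\textbf{2. The energy estimate.} Let $\theta$ and $j$ be the temperature and the mass flux of the remainder. The energy identity contains the term $\e^{-1}\int\theta\,j\cdot\nabla T$, which is as large as the dissipation. We do not try to absorb it. We bound the full norm by compact norms of $\theta$ and $j/\e$, and then show by contradiction that these are controlled by the data. This is where nondegeneracy enters. The scheme is modelled on Schatz's treatment of indefinite Galerkin problems \cite{Schatz}. The test functions for the macroscopic estimates are adapted from \cite{EGKM1}.

\textbf{3. The mass flux.} A dual Stokes problem and Hardy's inequality give a gain of $\e^{1/2}$ in \cite{EGMW,OW}. We need a full power of $\e$, and we get it by adding an adjoint Knudsen layer to the test function. Its velocity derivative is bounded by $1/\alpha$, where $\alpha$ is the weight of \cite{Chen} at zero drift, and so it misses $L^2$ only by a logarithm. We regularize by translating the layer in the normal variable, which preserves the half-space equation exactly.

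\textbf{4. The nonlinearity.} The iteration closes only for remainders of size $o(\e)$. This forces us to impose the second-order slip condition. We define it by pairing with the adjoint layer, in the spirit of the reciprocity formulas of \cite{TH}. The second-order Knudsen layer, which is singular \cite{HT}, is never constructed.

\medskip
\textbf{Outline.} Section \ref{sec:pre} collects the estimates on the collision operator, the boundary layer and the weight. Section \ref{sec:app} proves Theorem \ref{thm:ex} and constructs an approximate solution. Section \ref{sec:lin} solves the linearized problem, and Section \ref{sec:non} proves Theorem \ref{thm:main}.

\section{Preliminary}\label{sec:pre}

Constants are independent of $\e$, and $c>0$ may decrease from line to line. We write $\vv=(1+|v|^2)^{1/2}$ and $e_\varrho=e^{\varrho|v|^2}$. A bound containing $e_\varrho$ is asserted for every $\varrho>0$, with a constant depending on $\varrho$. Set
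\[
M_T=\p_TM=\frac{|v|^2-5T}{2T^2}M,\qquad Lg=-2Q(M,g)=\nu g-Kg,\qquad L^*\psi=M^{-1}L(M\psi).
\]
Then $\nu\simeq\vv$ and $\int Lg\,\psi=\int g\,L^*\psi$. For an orthogonal matrix $O$, the substitution $v=\sqrt T\,O\xi$ turns $L^*$ into $T^{-1/2}L^*|_{T=1}$. We decompose
\begin{equation}\label{P}
g=Pg+g^\perp,\qquad Pg=\sigma M+(j\cdot v)M+\theta M_T,
\end{equation}
where $g^\perp$ has zero mass, momentum and energy. Thus $\sigma=\frac13\int|v|^2g$ and $j=\int vg$.

We use the following result on the Milne problem with zero mass flux.

\begin{theorem}[\cite{BCN}]\label{thm:BCN}
Let $T=1$ and $\int\vv g^2M<\infty$. There is a unique pair $(g_\infty,\phi)$ with $g_\infty\in\operatorname{span}\{1,v_2,v_3,|v|^2\}$ and $\int_0^\infty\!\int e^{c\eta}\vv\phi^2M\dd v\dd\eta<\infty$ for some $c>0$, such that
\[
v_1\p_\eta\phi+L^*\phi=0\quad(\eta>0),\qquad \phi(0,v)=g-g_\infty\quad(v_1>0).
\]
\end{theorem}

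\subsection{Properties of the Boltzmann operator}

For $T=1$, the operator $f\mapsto M^{-1/2}K(M^{1/2}f)$ has the kernel $k=k^+-k^-$, where $k^+$ comes from $2Q^+(M,\cdot)$. By \cite{Gl},
\[
k^+=Cr^{-1}e^{-(r^2+t^2)/8},\quad k^-=C're^{-(|v|^2+|u|^2)/4},\qquad r=|v-u|,\quad t=\frac{|v|^2-|u|^2}{r}.
\]

\begin{lemma}\label{lem:k}
Let $|\vartheta|<1/4$. With $\bar k=r^{-1}e^{-c(r^2+t^2)}$,
\begin{equation}\label{grad}
k^\pm e^{\vartheta(|v|^2-|u|^2)}\lesssim\bar k,\qquad |\nabla_vk|e^{\vartheta(|v|^2-|u|^2)}\lesssim\frac{\vv}{r}\bar k,\qquad \int\bar k\dd u\lesssim\frac1{\vv}.
\end{equation}
If $\vartheta\ge0$ and a bounded function $f\ge0$ satisfies $f\lesssim\int|k|f\dd u+e^{-\vartheta|v|^2}$, then $f\lesssim e^{-\vartheta|v|^2}$.
\end{lemma}

\begin{proof}
The form $-(r^2+t^2)/8+\vartheta rt$ is negative definite, and $|\nabla_vt|\lesssim1+|v|/r$. This gives the first two bounds. The third is classical \cite{Gl,Guo}.

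The weight $w=\min(e^{\vartheta|v|^2},N)$ satisfies $w(v)/w(u)\le1+e^{\vartheta(|v|^2-|u|^2)}$. Hence $wf\le C\vv^{-1}\sup wf+C$ uniformly in $N$. The first term is absorbed for large $|v|$, and elsewhere $wf$ is bounded uniformly in $N$. Let $N\to\infty$.
\end{proof}

\begin{lemma}\label{lem:inv}
Let $Y_b$ and $Y^1_b$ be the spaces of functions with $Pg=0$ and with finite norms $\sup e^{b|v|^2}|g|$ and $\sup\vv e^{b|v|^2}|g|$ respectively. If $1/4<bT<1/2$, then $L:Y^1_b\to Y_b$ is invertible, and $L^{-1}$ depends smoothly on $T$.
\end{lemma}

\begin{proof}
The spaces do not depend on $T$. Conservation of energy shows that $Q$ is bounded from the second norm to the first, and $T\mapsto M$ is smooth in the second norm. So $L$ is a smooth family of bounded operators.

For invertibility take $T=1$ and $h\in Y_b$. The spectral gap gives a unique $g=M^{1/2}f$ with $f\in L^2$, $Pg=0$ and $\nu f=\int kf+M^{-1/2}h$. Since $k(v,\cdot)$ is bounded in $L^2$, $f$ is bounded. Lemma \ref{lem:k} and the equation then give $g\in Y_b^1$.
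\end{proof}

Let $A=v\otimes v-\frac13|v|^2I$, $\hat A=M^{-1}L^{-1}(MA)$ and $\hat B=M^{-1}L^{-1}(vM_T)$. By isotropy, $\hat A$ and $\hat B$ are radial multiples of $A$ and $v$, and
\begin{equation}\label{visc}
\int M\hat A_{ik}A_{lm}\dd v=\Lambda\big(\delta_{il}\delta_{km}+\delta_{im}\delta_{kl}-\tfrac23\delta_{ik}\delta_{lm}\big),\qquad \Lambda=\lambda T>0.
\end{equation}
By Lemmas \ref{lem:k} and \ref{lem:inv}, the functions $\hat A,\hat B$, their $T$-derivatives and their first $v$-derivatives are $O(e_\varrho)$. For arbitrary smooth fields $W=(T,j,p)$ with $T>0$, define
\begin{equation}\label{CE}
\begin{gathered}
F_0=M,\qquad F_1=M(j\cdot v-\hat B\cdot\nabla T),\\
F_2=pM+L^{-1}\big[Q(F_1,F_1)-(v\cdot\nabla F_1)^\perp\big],\qquad F_3=L^{-1}\big[2Q(F_1,F_2)-(v\cdot\nabla F_2)^\perp\big].
\end{gathered}
\end{equation}
These functions and their $x$-derivatives are $O(Me_\varrho)$, and $F_k(-v)=(-1)^kF_k(v)$. The system \eqref{ghost} is the explicit form \cite{Sone} of the conservation laws
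\begin{equation}\label{cons}
\dv\int vF_1\dd v=0,\qquad \dv\int v|v|^2F_1\dd v=0,\qquad \dv\int v\otimes v\,F_2\dd v=0.
\end{equation}

\subsection{Weighted $C^1$ estimate of the boundary layer}

The bound on $\p_\eta\phi$ below is the linear, zero-drift counterpart of the estimate in \cite{Chen}. We also need the velocity derivative, whose singularity is studied in \cite{CFLT}.

\begin{lemma}\label{lem:milne}
In Theorem \ref{thm:BCN}, suppose that $g$ and $\nabla_vg$ are $O(e_\varrho)$. Then, with $\alpha=(\eta^2+v_1^2)^{1/2}$,
\[
|\phi|+\alpha\big(|\p_\eta\phi|+|\nabla_v\phi|\big)\lesssim e^{-c\eta}e_\varrho.
\]
\end{lemma}

\begin{proof}
Let $f=M^{1/2}\phi$ and $H=\int kf\dd u$, so that $v_1\p_\eta f+\nu f=H$. Write $\omega=e^{-c\eta-\vartheta|v|^2}$, where $\vartheta<1/4$ is arbitrary. Polynomial factors are absorbed by lowering $c$ and $\vartheta$. By \eqref{grad}, $\int\bar k\,|u_1|^{-b}\dd u\lesssim1$ for $0\le b<1$.

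\textbf{Step 1: boundedness.} We have $|H|\lesssim\|f(\eta)\|_{L^2_v}$. Integrating in $\eta$ and using Cauchy--Schwarz gives $|f|\lesssim e^{-c\eta}(1+|v_1|^{-1/2})$. Hence $H$, and then $f$, is $O(e^{-c\eta})$. Lemma \ref{lem:k} applied to $\sup_\eta e^{c\eta}|f|$ gives $|f|+|H|+|\nabla_vH|\lesssim\omega$.

\textbf{Step 2: regularity of $H$.} The equation gives $|\p_\eta f|\lesssim\omega/|v_1|$. So $|f(\eta+t)-f(\eta)|\lesssim\omega(t/|v_1|)^{3/4}$ for $t>0$, and $|H(\eta+t)-H(\eta)|\lesssim\omega t^{3/4}$. Extend $H$ to $\eta<0$ by $H(0,v)$. Then $f=f^\flat+f^\sharp$, where
\[
f^\flat=\mathbf 1_{v_1>0}\,e^{-\nu\eta/v_1}\Big(f(0,v)-\frac{H(0,v)}\nu\Big),\qquad f^\sharp=\int_0^\infty e^{-\nu s}H(\eta-sv_1,v)\dd s.
\]
Direct differentiation gives $|\nabla_{\eta,v}f^\flat|\lesssim\omega/\alpha$. Moreover,
\[
|v_1\p_\eta f^\sharp|=\Big|\nu\int_0^\infty e^{-\nu s}\big[H(\eta,v)-H(\eta-sv_1,v)\big]\dd s\Big|\lesssim\omega|v_1|^{3/4}.
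\]
Thus $|\p_\eta f|\lesssim\omega\,\eta^{-1/2}|v_1|^{-1/2}$, and so $|\p_\eta H|\lesssim\omega\,\eta^{-1/2}$.

\textbf{Step 3: conclusion.} Differentiating under the integral sign,
\[
|\nabla_{\eta,v}f^\sharp|\lesssim\omega\Big(1+\int_0^\infty e^{-cs}|\eta-sv_1|^{-1/2}\dd s\Big)\lesssim\omega\,(1+\alpha^{-1/2}).
\]
The last step holds because the integral is homogeneous of degree $-1/2$ in $(\eta,v_1)$ and bounded on the unit circle.
\end{proof}

For $y\in\p\O$, let $M_0,L_0,\hat A_0,\hat B_0$ be the above objects at temperature $T_w(y)$. Choose locally a smooth rotation $O(y)$ with $Oe_1=n$, and substitute
\begin{equation}\label{subs}
v=\sqrt{T_w}\,O\xi,\qquad \eta=T_w\zeta.
\end{equation}
For a linear combination $g$ of the components of $\hat A_0$ and $\hat B_0$, Theorem \ref{thm:BCN} yields a collision invariant $g_\infty$ and a layer $\cK[g](y,\eta,v)$ with
\[
(v_n\p_\eta+L_0^*)\cK[g]=0,\qquad \cK[g](0)=g-g_\infty\quad(v_n>0).
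\]
By uniqueness, these are equivariant under orthogonal maps fixing $n$. So there are constants $k_0,k_c,k_T,k_s$ such that, for $e\in\R^3$ and $a\perp n$,
\begin{equation}\label{const}
\begin{aligned}
M_0\,(\hat B_0\cdot e)_\infty&=\big(k_0e_n+k_cT_w^{-1/2}e_\tau\cdot v\big)M_0+k_TT_we_nM_T,\\
(\hat A_0:n\otimes a)_\infty&=k_sT_w\,a\cdot v.
\end{aligned}
\end{equation}
This defines the thermal creep coefficient $k_c$ in \eqref{creep}.

From now on $\alpha=(\eta^2+v_n^2)^{1/2}$, and $\nabla_y$ is taken at fixed $(\eta,v)$. If the coefficients of $g$ are smooth in $y$, Lemma \ref{lem:milne} gives
\begin{equation}\label{layer}
|\cK[g]|+\alpha\big(|\p_\eta\cK[g]|+|\nabla_y\cK[g]|\big)\lesssim e^{-c\eta}e_\varrho.
\end{equation}
In particular $|\cK[g](\e)-\cK[g](0)|\lesssim\min(1,\e/|v_n|)e_\varrho$. We shall use the elementary bounds
\begin{equation}\label{logs}
\begin{gathered}
\int\frac{e^{-c|v|^2}}\alpha\dd v\lesssim\log\Big(2+\frac1\eta\Big),\qquad \int_\e^\infty\!\!\int\frac{e^{-c\eta-c|v|^2}}{\alpha^2}\dd v\dd\eta\lesssim\ell,\\
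\int|v_n|\min\Big(1,\frac\e{|v_n|}\Big)^2e^{-c|v|^2}\dd v\lesssim\e^2\ell.
\end{gathered}
\end{equation}

For $a\perp n$, define the adjoint layer by
\[
\Phi_a(y,\eta,v)=\cK[\hat A_0:n\otimes a](y,\eta,v-2v_nn),\qquad \Psi_a=(\eta+k_sT_w)\,a\cdot v+\hat A_0:n\otimes a+\Phi_a.
\]
Both functions are odd in $v_\tau$ and are annihilated by $-v_n\p_\eta+L_0^*$. By \eqref{const}, $\Psi_a(0)=0$ for $v_n<0$. Let $\cD_0$ be the operator $\cD$ at $\e=0$.

\begin{lemma}\label{lem:pair}
Let $q\in\R$. For any function $G$ on the wall,
\begin{equation}\label{pair1}
\int v_nG\,(q+\Psi_a(0))\dd v=\int_{v_n>0}v_n\,\cD G\,(q+\Psi_a(0))\dd v+O(\e|z[G]||a|),
\end{equation}
and the error term vanishes if $\cD$ is replaced by $\cD_0$. For $t\ge0$ and $b\in\R^3$,
\begin{equation}\label{pair2}
\int v_nM_0\cK[g](t)(q+\Psi_a(0))\dd v=0,\qquad \int v_n(b\cdot v)M_0(q+\Psi_a(0))\dd v=q\,b\cdot n+\Lambda\,b\cdot a.
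\end{equation}
\end{lemma}

\begin{proof}
For \eqref{pair1}, use $\int_{v_n>0}v_nM_w=1$ and $\int_{v_n>0}v_nM_w\Psi_a(0)=O(\e|a|)$, which follows from oddness in $v_\tau$. If $(v_n\p_\eta+L_0)G=0$, then $\int v_nG(q+\Psi_a)\dd v$ is independent of $\eta$. Apply this to $M_0\cK[g](\eta+t)$ and to $(b\cdot v)M_0$, let $\eta\to\infty$, and use \eqref{visc}.
\end{proof}

\subsection{Properties of the velocity weight}

Let $T(x)$ be bounded in $C^1(\bar\O)$ with $c\le T\le\frac23T_*$, and let $M=M[T(x)]$. Define
\[
m(x,v)=\max\Big\{M,\ \exp\Big(-\e^{-1/2}-\frac{|v|^2}{2T_*}\Big)\Big\},
\]
\[
|g|_\pm^2=\int\vv^{\pm1}\frac{g^2}m\dd v,\qquad |g|_\infty=\sup_v\vv^3\frac{|g|}{\sqrt m}.
\]
For small $\e$ we have $m=M$ on $\{|v|\le N_\e\}$, where $N_\e=c\e^{-1/4}$. Also
\begin{equation}\label{m}
M\le m\lesssim e^{-|v|^2/2T_*},\qquad |\nabla_x\log m|\lesssim\min(\vv^2,\e^{-1/2}).
\end{equation}
Consequently $|g|_+\lesssim|g|_\infty$, and $|\int g\psi|\lesssim|g|_-$ whenever $\psi=O(e_\varrho)$. For such $\psi$,
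\begin{equation}\label{tail}
\Big|\int g\psi\Big(1-\frac Mm\Big)\dd v\Big|\le\int_{|v|>N_\e}|g\psi|\dd v\lesssim\e^{10}|g|_-.
\end{equation}

\begin{lemma}\label{lem:m}
Uniformly in $x$ and in small $\e$,
\begin{gather}
|Q(g,h)|_-\lesssim|g|_+|h|_+,\qquad |\vv^{-1}Q^\pm(g,h)|_\infty\lesssim|g|_\infty|h|_\infty,\label{Q}\\
|\vv Kg|_\infty+|\vv Q^+(M,g)|_\infty\lesssim|g|_\infty,\label{K}\\
\int\frac{g\,Lg}m\dd v\ge c|g^\perp|_+^2-C\e^{10}|g|_+^2.\label{gap}
\end{gather}
\end{lemma}

\begin{proof}
As a function of $E=|v|^2/2$, $\log(m/m(0))$ is convex and vanishes at $0$, so it is superadditive. Moreover $m(0)\simeq1$, and $me^{E/T_*}$ is nonincreasing. Conservation of energy therefore gives
\[
m(v')m(v_*')\lesssim m(v)\,e^{-|v_*|^2/2T_*}.
\]
Together with $\vv\le\langle v'\rangle\langle v'_*\rangle$, this gives the second bound in \eqref{Q}. The first follows from Cauchy--Schwarz and the change of variables $(v,v_*)\mapsto(v',v'_*)$.

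Next, $m/M=\max(1,be^{2\vartheta|v|^2/T})$ for some $b>0$, where $\vartheta=\frac14(1-T/T_*)$ stays in a compact subset of $(0,\frac14)$. Thus, in the variables $v/\sqrt T$, conjugating $K$ by $\sqrt m$ instead of $\sqrt M$ multiplies the kernel by at most $1+e^{\vartheta(|u|^2-|v|^2)}$. By \eqref{grad}, the new kernel is $O(\bar k)$. This proves \eqref{K}.

In \eqref{gap} we may replace $g$ by $g^\perp$, using \eqref{tail} and the fact that $Lg$ has no moments. Write $g^\perp=g_1+g_2$ with $g_1=g^\perp\mathbf 1_{|v|\le N_\e}$. Since $m=M$ on the support of $g_1$, the spectral gap gives
\[
\int g_1Lg_1/m\ge c|g_1|_+^2-C|Pg_1|_+^2,
\]
and $Pg_1=-Pg_2$ is $O(\e^{10}|g_2|_+)$. The remaining terms are $\int\nu g_2^2/m$ and three terms containing $K$. In each of the latter, one velocity exceeds $N_\e$, so by Schur's test they are $O(N_\e^{-1/2})|g^\perp|_+^2$.
\end{proof}

\section{The limit system and the approximate solution}\label{sec:app}

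\subsection{The linearized limit system and the proof of Theorem \ref{thm:ex}}

The linearization of \eqref{ghost} at $W_0$ in the direction $(\theta,j,p)$ is
\begin{equation}\label{lin}
\begin{cases}
\dv j=0,\qquad -\Delta(\kappa\theta)+\frac52(j\cdot\nabla T_0+j_0\cdot\nabla\theta)=0,\\
-\dv(2\Lambda Dj)+\nabla p-\dv(\mathcal B_2\theta+\mathcal B_0j)=0,
\end{cases}
\end{equation}
where $\mathcal B_i$ is a differential operator of order $i$ with smooth coefficients.

\begin{lemma}\label{lem:fred}
For $k\ge0$, the last two expressions in \eqref{lin} define a Fredholm operator of index zero
\[
(H^{k+2}\cap H^1_0)\times\{j\in H^{k+1}\cap H_0^1:\dv j=0\}\times H^k/\R\ \longrightarrow\ H^k\times H^{k-1},
\]
whose kernel consists of smooth fields. If $W_0$ is nondegenerate, then \eqref{lin} has a smooth solution for all smooth Dirichlet data for $(\theta,j)$ with $\int_{\p\O}j\cdot n=0$.
\end{lemma}

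\begin{proof}
Drop the terms $j\cdot\nabla T_0+j_0\cdot\nabla\theta$ and $\mathcal B_0j$. What remains is a triangular system made of a Dirichlet problem and a Stokes problem, so it is invertible for every $k$ \cite{ADN,Galdi}. The dropped terms gain one derivative. They are therefore compact, and solutions are smooth by induction on $k$. Boundary data are removed by an extension, chosen divergence-free for $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
After subtracting an extension of the boundary data, \eqref{ghost} is a smooth map between the spaces of Lemma \ref{lem:fred} with $k=2$. Nearby domains are pulled back by diffeomorphisms close to the identity, with the Piola transform for $j$. At a nondegenerate solution, the implicit function theorem gives nearby solutions with invertible derivative. These are smooth, by alternating elliptic regularity for $T$ and for $(j,p)$. For constant $T_0$ and $j_0=0$, the system \eqref{lin} gives $\theta=0$ and then $j=0$. This proves (i).

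For (ii), let $H$ be harmonic, equal to $1$ on the inner sphere and to $0$ on the outer one. Set $j_0=0$ and $T_0^{3/2}=1+(t^{3/2}-1)H$. The divergence of the stress in \eqref{ghost} is a radial field, hence a gradient, and this determines $p_0$. The operator of Lemma \ref{lem:fred} depends analytically on $t\in(0,\infty)$ and is invertible at $t=1$. Locally in $t$, its invertibility is equivalent to the nonvanishing of an analytic determinant. So it fails only on a discrete set.
\end{proof}

\subsection{The slip conditions}

Fix a nondegenerate $W_0$. Let $g=\hat B_0\cdot\nabla T_0(y)$, and define the Knudsen layer and its mass flux by
\[
G^K=M_0\cK[g],\qquad j^K=\int vG^K\dd v.
\]
By \eqref{pair2}, $j^K\cdot n=0$. Let $W_1=(T_1,j_1,p_1)$ be smooth fields with
\begin{equation}\label{jump}
T_1=k_TT_w\,\p_nT_0\qquad\text{on }\p\O.
\end{equation}
Put $W=W_0+\e W_1$ and $F^I=\sum_{k=0}^3\e^kF_k[W]$.

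The function $Z=\cK[g](0)+g_\infty-g$ vanishes for $v_n>0$, and $M_0Z$ carries no mass flux. Hence $\cD(M_0Z)=0$. By \eqref{creep}, \eqref{const} and \eqref{jump}, on the wall
\[
F^I+\e G^K(0)=(1-\e k_0\p_nT_0)\,M_0(v-\e u_w)+\e M_0Z+O(\e^2),
\]
and $\cD$ annihilates the first term as well. Taylor's formula in $\e$ thus gives
\begin{equation}\label{h2}
\cD\big(F^I+\e G^K(0)\big)=\e^2h_2+O(\e^3M_0^{3/4}),\quad h_2=\cD_0\big[(j_1\cdot v-\p_nT_1\,\hat B_0\cdot n)M_0\big]+h_2'.
\end{equation}
Here $h_2'$ is determined by $W_0$ and \eqref{jump} alone, because $F_1$ depends only on $T$, $\nabla T$ and $j$. The flux of the left side of \eqref{h2} is exactly $\e^2j_1\cdot n$, so $\int_{v_n>0}v_nh_2'=0$.

With all fluid quantities evaluated at $y$, define
\[
s(y,\eta,v)=-v_\tau\cdot\nabla_yG^K+Q\big(2(\eta\,\p_nT_0+T_1)M_T+2F_1[W_0]+G^K,\ G^K\big).
\]
The curvature of the wall enters through the first term. The second-order slip condition requires that at each $y$, for all $q\in\R$ and $a\perp n$,
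\begin{equation}\label{slip2}
q\,j_1\cdot n+\Lambda\,j_1\cdot a=\int_0^\infty\!\!\int s\,(q+\Psi_a)\dd v\dd\eta-\int_{v_n>0}v_nh_2'\,(q+\Psi_a(0))\dd v.
\end{equation}
The integrals converge by \eqref{layer} and \eqref{logs}. All our constructions commute with rotations and scalings. So after the substitution \eqref{subs}, each integrand is a finite sum of smooth functions of $y$ times fixed functions of $(\zeta,\xi)$. Hence \eqref{slip2} prescribes smooth boundary values for $j_1$. Taking $a=0$ gives
\[
j_1\cdot n=-\dv_{\p\O}\int_0^\infty j^K\dd\eta,
\]
whose integral over $\p\O$ vanishes.

We now let $W_1$ be the solution of \eqref{lin}, \eqref{jump} and \eqref{slip2} given by Lemma \ref{lem:fred}. The function $M_0\hat B_0\cdot n$ is even in $v_\tau$ and carries no mass flux. Lemma \ref{lem:pair} therefore turns \eqref{slip2} into
\begin{equation}\label{match}
\int_{v_n>0}v_nh_2\,(q+\Psi_a(0))\dd v=\int_0^\infty\!\!\int s\,(q+\Psi_a)\dd v\dd\eta.
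\end{equation}

\subsection{The residual}

From now on $T=T_0+\e T_1$, and $M,L,P,m,F_k,\hat A,\Lambda$ refer to $W=W_0+\e W_1$. We choose $d_0$ so small that $|T(x)-T_w(y)|\le T(x)/10$ for $d<d_0$ and small $\e$. Then any function that is $O(M[T']e_\varrho)$, with $T'$ between these two temperatures, is $O(M^{7/8})$. Layer functions are evaluated at
\[
y=y(x),\qquad \eta=d(x)/\e+\e.
\]
The approximate solution is
\[
F_a=F^I+\e F^K,\qquad F^K=\chi(d)\,G^K(y,\eta,v).
\]
We add a constant to $p$ so that $\iint|v|^2F_a=3|\O|$. This constant is $O(1)$, since $\frac13\int|v|^2F^I=1+\e^2p$ and $\iint|v|^2F^K=O(\e)$. It does not affect \eqref{h2}.

\begin{lemma}\label{lem:res}
Let $S_a=\e^{-1}Q(F_a,F_a)-v\cdot\nabla F_a$ and $h_a=-\cD F_a$. Then $S_a=S^I+\e\chi s+S'$, where $S'$ is supported in $\{d<d_0\}$ and
\[
|S^I|\lesssim\e^3M^{3/4},\qquad \Big|\int vS^I\dd v\Big|\lesssim\e^4,\qquad |s|+\e^{-2}|S'|\lesssim\frac{e^{-c\eta}}\alpha M^{3/4}.
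\]
Moreover, with $G^\delta=G^K(\e)-G^K(0)$,
\[
h_a=-\e^2h_2-\e\,\cD G^\delta+O(\e^3M^{3/4}),\qquad |G^\delta|\lesssim\min(1,\e/|v_n|)M^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $S^I$ be the residual of $F^I$. By \eqref{CE},
\[
-S^I=\e P(v\cdot\nabla F_1)+\e^2P(v\cdot\nabla F_2)+\e^3v\cdot\nabla F_3-\sum_{i+k\ge4}\e^{i+k-1}Q(F_i,F_k).
\]
The fields $W$ satisfy \eqref{cons} up to $O(\e^2)$, so by parity both projections are $O(\e^2)$. The first and third terms are even in $v$, and $Q$ conserves momentum. This gives the bounds on $S^I$.

Since $(v_n\p_\eta+L_0)G^K=0$,
\[
S_a-S^I=2Q(F^I-M_0,F^K)+\e Q(F^K,F^K)-\e\chi\,(v\cdot\nabla_xy)\cdot\nabla_yG^K-\e\chi'v_nG^K.
\]
Here $v\cdot\nabla_xy=v_\tau+O(d|v|)$, and
\[
F^I(x)-M_0=\e\big[(\eta\,\p_nT_0+T_1)M_T+F_1[W_0]\big](y)+O\big(\e^2(1+\eta)^2M^{7/8}\big).
\]
Where $\chi\ne1$ we have $\eta\gtrsim1/\e$. The bounds on $s$ and $S'$ now follow from \eqref{layer}. The last claim follows from \eqref{h2} and \eqref{layer}.
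\end{proof}

\section{The linearized problem}\label{sec:lin}

We write $\|\cdot\|$ for the norm of $L^2(\O)$, and $\|R\|_\pm$ for the $L^2(\O)$ norm of $|R|_\pm$. We write $\|R\|_\infty$ for the essential supremum of $|R|_\infty$, over $\O$ or over the incoming boundary as appropriate. On the wall, $|R|_\gamma^2=\int_{\p\O}\int|v_n|R^2/m$, with parts $|R|_{\rm in}$ for $v_n>0$ and $|R|_{\rm out}$ for $v_n<0$.

Let $(\sigma,j,\theta)$ be the components \eqref{P} of $R$, and set $\|PR\|=\|(\sigma,j,\theta)\|$. Put
\[
G=\e^{-1}(F_a-M)=F_1+\e F_2+\e^2F_3+F^K,
\]
so that $\|G\|_\infty\lesssim1$. We study
\begin{equation}\label{LP}
\cL R:=v\cdot\nabla R+\e^{-1}LR-2Q(G,R)=S,\qquad \cD R=h,\qquad \int_\O\sigma=0,
\end{equation}
in the Banach space $\cX=\{R:\|R\|_\infty+\|\vv^{-1}v\cdot\nabla R\|_\infty<\infty\}$. Its elements have bounded traces, and Green's formula gives
\begin{equation}\label{weak}
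-\iint R\,v\cdot\nabla\psi+\e^{-1}\iint LR\,\psi-2\iint Q(G,R)\psi=\iint S\psi+\int_{\p\O}\int v_nR\psi.
\end{equation}

For a function $f$ of $x$, let
\[
[f]=\inf\big\{\|\nabla\bar f\|+\e^{-1}\|f-\bar f\|:\bar f\in H_0^1\big\}.
\]
We measure $R$ by
\begin{gather*}
\cE_0=\e^{-1}\|R^\perp\|_++\e^{-1}\|\sigma\|+[j]+[\theta],\qquad \cE=\cE_0+\e^{-1/2}|R|_\gamma,\\
J=\e^{-1}\|j\|,\qquad \tn R=\cE+J+\e^{1/2}\|R\|_\infty.
\end{gather*}
Hardy's inequality $\|\bar f/d\|\lesssim\|\nabla\bar f\|$ gives
\begin{equation}\label{hardy}
\|R\|_++\e^{-1}\|e^{-cd/\e}R\|_+\lesssim\cE_0.
\end{equation}

Call $(U,q)$ \emph{admissible} if $U\in H^2\cap H^1_0$, $\dv U=0$ and $q\in H^1$. For such a pair set $a=\chi(d)(\p_nU)_\tau$ and
\begin{equation}\label{psi}
\psi=U\cdot v+\e\big(q+\psi_1+k_sT_w\,a\cdot v+\Phi_a\big),\qquad \psi_1=\hat A:\nabla U.
\end{equation}
On the wall, $\nabla U=n\otimes a$. Define
\[
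\cI(U,q)=\iint S\psi+\e\int_{\p\O}\int_{v_n>0}v_nh\,(q+\Psi_a(0)).
\]
We measure the data by
\begin{gather*}
\cN=\|S\|_-+\e^{-1}\|d\,PS\|+\e^{-1/2}|h|_{\rm in},\qquad \cN_\infty=\e^{3/2}\|\vv^{-1}S\|_\infty+\e^{1/2}\|h\|_\infty,\\
\cN_1=\e^{-2}\sup\big\{|\cI(U,q)|:(U,q)\text{ admissible},\ \|U\|_{H^2}+\|q\|_{H^1}\le1\big\}.
\end{gather*}

\begin{proposition}\label{prop:lin}
Let $\e$ be small. If $\cN_\infty<\infty$ and $\iint S+\int_{\p\O}\int_{v_n>0}v_nh=0$, then \eqref{LP} has a unique solution $R\in\cX$, and $\tn R\lesssim\cN+\cN_1+\cN_\infty$.
\end{proposition}

In the next three lemmas, $R\in\cX$ is any solution of \eqref{LP} and $\e$ is small.

\subsection{Energy and macroscopic estimates}

\begin{lemma}\label{lem:energy}
We have $\cE^2\lesssim\cN^2+\|PR\|^2+\|PR\|\,J$.
\end{lemma}

\begin{proof}
Let $P_\gamma R=z[R]M/z[M]$ and $\mathsf D=\e^{-1}\|R^\perp\|_++\e^{-1/2}|R-P_\gamma R|_{\rm out}$. For $v_n>0$,
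\[
R-P_\gamma R=h+z[R]\,(M_w-M/z[M]),
\]
and the last bracket is $O(\e M^{3/4})$ with zero flux. Hence
\begin{equation}\label{bd}
|R-P_\gamma R|_\gamma\lesssim\e^{1/2}(\mathsf D+\cN+\e\cE).
\end{equation}

\textbf{Step 1: energy.} Multiply the equation by $R/(\e m)$ and integrate. To treat the boundary term, expand $R=P_\gamma R+(R-P_\gamma R)$ on both halves of the boundary. Apart from the one with $h$, the cross terms vanish up to the tail error in \eqref{tail}. So
\[
\e^{-1}\big(|R|_{\rm out}^2-|R|_{\rm in}^2\big)\ge\e^{-1}|R-P_\gamma R|^2_{\rm out}-C(\cN\cE+\cN^2+\e\cE^2).
\]
The transport term also produces $\frac1{2\e}\iint R^2\,v\cdot\nabla\log m/m$. Its weight is odd in $v$, so the part quadratic in $PR$ is $O(J\|PR\|)$. By \eqref{m}, the rest is $O(\|PR\|\mathsf D+\e^{1/2}\mathsf D^2)$. The term with $L$ is handled by \eqref{gap}. By \eqref{Q} and \eqref{tail}, the term with $Q(G,R)$ is $O(\|PR\|\mathsf D+\e\cE^2)$.

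For the source, write $R=(\bar j\cdot v)M+\bar\theta M_T+R'$ with $\bar j,\bar\theta\in H^1_0$ and $\|\nabla(\bar j,\bar\theta)\|+\e^{-1}\|R'\|_+\lesssim\cE$. By \eqref{tail} and Hardy's inequality, the source term is $O(\cN\cE)$. Therefore
\begin{equation}\label{D}
\mathsf D^2\lesssim\cN\cE+\cN^2+\e^{1/2}\cE^2+\|PR\|(\mathsf D+J).
\end{equation}

\textbf{Step 2: pressure.} Choose $X\in H_0^1$ with $\dv X=\sigma$ and $\|X\|_{H^1}\lesssim\|\sigma\|$ \cite{Galdi}. For any $X\in H^1_0$, the test function $X\cdot v$ in \eqref{weak} gives
\begin{equation}\label{mom}
\int\sigma\dv X+\iint R^\perp A:\nabla X=-\iint S\,X\cdot v=O(\e\cN\|\nabla X\|).
\end{equation}
Hence $\e^{-1}\|\sigma\|\lesssim\mathsf D+\cN$.

\textbf{Step 3: temperature and mass flux.} Let $\bar\theta\in H^2\cap H^1_0$ solve $\bar\theta-\e^2\Delta\bar\theta=\theta$. Set
\[
Y^2=-\int\theta\Delta\bar\theta=\|\nabla\bar\theta\|^2+\e^2\|\Delta\bar\theta\|^2.
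\]
Elliptic regularity and the trace inequality give
\[
[\theta]+\|\nabla\bar\theta\|+\e\|\nabla^2\bar\theta\|+\e^{1/2}\|\nabla\bar\theta\|_{L^2(\p\O)}\lesssim Y.
\]
Take $\psi=\frac15(|v|^2-5T)\,v\cdot\nabla\bar\theta$ in \eqref{weak}. We have
\[
\int Mv_iv_k(|v|^2-5T)\dd v=0,\qquad \int M_Tv_iv_k(|v|^2-5T)\dd v=5\delta_{ik}.
\]
So the first term of \eqref{weak} is $Y^2+O((\|PR\|+\mathsf D)Y)$, and $P_\gamma R$ does not contribute to the boundary term. Using \eqref{Q} and \eqref{bd} for the other terms, we get $Y\lesssim\mathsf D+\cN+\|PR\|+\e\cE$.

For $j$, let $\mathbb L=\Delta+\frac13\nabla\dv$, solve $\bar j-\e^2\mathbb L\bar j=j$ in $H^2\cap H_0^1$, and take $\psi=T^{-1}A:\nabla\bar j$. The leading term is now
\[
-\int j\cdot\mathbb L\bar j=\|\nabla\bar j\|^2+\tfrac13\|\dv\bar j\|^2+\e^2\|\mathbb L\bar j\|^2,
\]
and $P_\gamma R$ drops out by parity. So $[j]$ obeys the same bound as $[\theta]$.

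\textbf{Step 4: the trace.} Multiply the equation by $\chi(d)e^{-d/\e}v_n\vv^{-2}R/m$. By \eqref{m}, \eqref{Q} and \eqref{hardy},
\[
\int_{\p\O}z[R]^2\lesssim\int_{\p\O}\int\frac{v_n^2}{\vv^2}\frac{R^2}m\lesssim\e^{-1}\|e^{-d/2\e}R\|_+^2+\|S\|_-\|e^{-d/\e}R\|_+\lesssim\e(\cE_0+\cN)^2.
\]
Steps 2--4 and \eqref{bd} give $\cE\lesssim\mathsf D+\cN+\|PR\|$. Combine this with \eqref{D} and Young's inequality.
\end{proof}

\subsection{Estimate of the mass flux}

Write $R=\theta M_T+\e\tilde R$ and $\tilde j=j/\e$, so that $\|\tilde R\|_+\lesssim\cE+J$. For admissible $(U,q)$ define
\begin{equation}\label{a}
\fa(U,q)=\iint\tilde R\,v\cdot\nabla\big(q+\psi_1+k_sT_w\,a\cdot v\big)+2\iint\big[Q(F_1,\tilde R)+\theta\,Q(F_2,M_T)\big]\psi_1.
\end{equation}

\begin{lemma}\label{lem:stokes}
For admissible $(U,q)$,
\begin{equation}\label{dual}
\big|\fa(U,q)+\e^{-2}\cI(U,q)\big|\lesssim\cE\,\|e^{-cd/\e}\nabla a\|+(\e\ell)^{1/2}(\cE+J)\|U\|_{H^2}.
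\end{equation}
Consequently,
\begin{equation}\label{J}
J\lesssim\cE+\cN_1+\|\tilde j\|_{(H^1)'}.
\end{equation}
\end{lemma}

\begin{proof}
Insert \eqref{psi} in \eqref{weak} and divide by $\e^2$.

\textbf{Step 1: the interior terms.} Since $\dv U=0$, we have $L^*\psi_1=v\cdot\nabla(U\cdot v)$, so the two most singular terms cancel. Apart from $\Phi_a$, the left side of \eqref{weak} contributes
\[
-\e^{-1}\iint R\,v\cdot\nabla(q+\psi_1+k_sT_w\,a\cdot v)-2\e^{-1}\iint Q(G,R)\psi_1.
\]
The part $\theta M_T$ of $R$ drops out of the first integral, because $M_T$ is even and $\int v\otimes v\,M_T=0$. Also $Q(F_1,M_T)$ is odd while $\psi_1$ is even. So the expression equals $-\fa(U,q)$, up to $O(\e(\cE+J)\|\nabla U\|)$ and the contribution of $F^K$. By \eqref{hardy}, the latter is at most
\[
C\cE\|e^{-cd/\e}\nabla U\|\lesssim\e^{1/2}\cE\|U\|_{H^2}.
\]
Here and below we use that traces of $\nabla U$ on the level sets of $d$ are bounded in $L^2$ by $C\|U\|_{H^2}$.

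\textbf{Step 2: the adjoint layer.} Since $(-v_n\p_\eta+L_0^*)\Phi_a=0$, the contribution of $\e\Phi_a$ is
\[
-\e^{-1}\iint R\,v\cdot\nabla'\Phi_a-2\e^{-2}\iint Q(F_a-M_0,R)\Phi_a,
\]
where $\nabla'$ acts only on $a$ and $y$. We have $|F_a-M_0|_+\lesssim\e(1+\eta)$, and \eqref{layer} gives
\[
|\nabla'\Phi_a|\lesssim(|\nabla a|+|a|/\alpha)\,e^{-c\eta}e_\varrho.
\]
By \eqref{hardy} and the second bound in \eqref{logs}, this contribution is bounded by the right side of \eqref{dual}.

\textbf{Step 3: the wall.} On $\p\O$,
\[
\psi=\e(q+\Psi_a(0))+O\big(\e\min(1,\e/|v_n|)\,|a|\,e_\varrho\big).
\]
By \eqref{pair1} and \eqref{logs}, the right side of \eqref{weak} equals $\cI(U,q)+O(\e^2\ell^{1/2}|R|_\gamma\|U\|_{H^2})$. Since $|R|_\gamma\le\e^{1/2}\cE$, this proves \eqref{dual}.

\textbf{Step 4: proof of \eqref{J}.} By \eqref{visc}, the part $(\tilde j\cdot v)M$ of $\tilde R$ contributes to $\fa$ the quantity
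\begin{equation}\label{jpart}
\int\tilde j\cdot\big(\nabla q+\dv(2\Lambda DU)+\mathfrak b\,\nabla U\big),
\end{equation}
where the coefficients $\mathfrak b$ are bounded in $C^1$. The other terms in $\fa$ are $O(\cE\|U\|_{H^2})$. Solve the Stokes problem $\nabla q+\dv(2\Lambda DU)=\tilde j$ with $(U,q)$ admissible and $\|U\|_{H^2}+\|q\|_{H^1}\lesssim J$. Then \eqref{dual} gives
\[
J^2\lesssim J\big(\cE+\cN_1+\|\tilde j\|_{(H^1)'}+(\e\ell)^{1/2}J\big),
\]
and \eqref{J} follows.
\end{proof}

\subsection{A priori estimate}

\begin{lemma}\label{lem:apriori}
We have $\cE+J\lesssim\cN+\cN_1$.
\end{lemma}

\begin{proof}
Since $\|PR\|\lesssim\|\theta\|+\e(\cE+J)$, Lemmas \ref{lem:energy} and \ref{lem:stokes} give
\begin{equation}\label{garding}
\cE+J\lesssim\cN+\cN_1+\|\theta\|+\|\tilde j\|_{(H^1)'}.
\end{equation}
If the lemma fails, there is a sequence $\e\to0$ with $\cE+J=1$ and $\cN+\cN_1\to0$. Along a subsequence:
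\begin{itemize}
\item $\theta$ converges strongly in $L^2$ to an element of $H_0^1$, by the definition of $[\theta]$;
\item $\tilde R$ converges weakly in $L^2(e^{|v|^2/2T_*})$;
\item $\tilde j$ converges weakly in $L^2$, and so strongly in $(H^1)'$.
\end{itemize}
We keep the names $\theta,\tilde R,\tilde j$ for the limits, and evaluate all coefficients at $W_0$. Since $m=M$ for $|v|\le N_\e$, the limit $\tilde R$ lies in $L^2(\vv M^{-1})$. By \eqref{garding}, we reach a contradiction once we show that $\theta=0$ and $\tilde j=0$.

\textbf{Step 1: identification of $\tilde R$.} A dot denotes the derivative with respect to $W$ in the direction $(\theta,\tilde j,0)$. Using compactly supported test functions in \eqref{weak}, we get
\[
L\tilde R=-v\cdot\nabla(\theta M_T)+2\theta\,Q(F_1,M_T).
\]
Differentiating the identity $2Q(M,F_1)=v\cdot\nabla M$ shows that $\dot F_1$ solves the same equation. The functions $\tilde R$ and $\dot F_1$ have the same mass flux, and neither has an $M_T$ component. Hence $\tilde R=\dot F_1+\tilde\sigma M$ with $\int\tilde\sigma=0$. Divide \eqref{mom} by $\e$ and pass to the limit. As $\dot F_1$ is odd, we find $\nabla\tilde\sigma=0$. Thus $\tilde R=\dot F_1$.

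\textbf{Step 2: conservation laws.} Use the test function $\varphi(x)|v|^2$ with $\varphi\in C_c^\infty(\O)$. Since $\e^{-1}\|d\,PS\|\to0$, we obtain $\dv\int v|v|^2\dot F_1=0$.

For smooth admissible $(U,q)$, the right side of \eqref{dual} tends to zero. So
\begin{equation}\label{a0}
\fa(U,q)=0,
\end{equation}
with $\tilde R=\dot F_1$ in \eqref{a}. The term with $k_s$ now vanishes by parity. The constant added to $p$ plays no role, since $Q(M,M_T)=0$.

Taking $U=0$ gives $\dv\tilde j=0$. Hence the first line of \eqref{lin} holds, and it implies $\theta\in H^2$.

\textbf{Step 3: the boundary condition for $\tilde j$.} Write $\dot F_1=(\tilde j\cdot v)M+F'$. Then $F'$ is linear in $(\theta,\nabla\theta)$, so it is $H^1$ in $x$. On the wall, $F'=-\p_n\theta\,M\hat B\cdot n$ is even in $v_\tau$, while $\psi_1$ is odd in $v_\tau$. We may therefore integrate $\iint F'\,v\cdot\nabla\psi_1$ by parts with no boundary term. By \eqref{jpart}, equation \eqref{a0} becomes
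\[
\int\tilde j\cdot\big(\nabla q+\dv(2\Lambda DU)\big)=\int\mathfrak F:\nabla U
\]
for some $\mathfrak F\in L^2$.

By Lax--Milgram, there is a divergence-free $j^\sharp\in H_0^1$ with $-\int2\Lambda Dj^\sharp:DU=\int\mathfrak F:\nabla U$ for all divergence-free $U\in H^1_0$. It satisfies the same identity as $\tilde j$. Every smooth field is of the form $\nabla q+\dv(2\Lambda DU)$ with $(U,q)$ smooth and admissible. Hence $\tilde j=j^\sharp\in H_0^1$.

\textbf{Step 4: the momentum equation.} By \eqref{CE},
\[
-2Q(M,F_2)=Q(F_1,F_1)-v\cdot\nabla F_1+P(v\cdot\nabla F_1).
\]
The last term is radial in $v$ for every $W$, and radial functions are orthogonal to $\psi_1$. Differentiate this identity and test it against $\psi_1$, for a divergence-free $U\in C_c^\infty(\O)$. This gives
\[
\iint\dot F_2\,v\otimes v:\nabla U=\iint L\dot F_2\,\psi_1=\fa(U,0)=0.
\]
So the linearization of the last equation in \eqref{cons} holds for some pressure in $L^2$. Thus $(\theta,\tilde j)$, with this pressure, is in the kernel described in Lemma \ref{lem:fred}. By nondegeneracy, $\theta=0$ and $\tilde j=0$.
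\end{proof}

\subsection{Weighted $L^\infty$ estimate and solvability}

We use the $L^2$--$L^\infty$ method of \cite{Guo,EGKM2}, keeping velocity averages on the right side. For $t\in[0,1]$, let
\[
\cL_tR=v\cdot\nabla R+\e^{-1}(\nu R-tKR)-2tQ(G,R),\qquad \cD_tR=R-tM_wz[R].
\]

\begin{lemma}\label{lem:inf}
There are $N$ and $\varphi_1,\dots,\varphi_N\in C_c(\R^3)$ such that for small $\e$, all $t\in[0,1]$ and all $R\in\cX$,
\[
\|R\|_\infty\lesssim\e\|\vv^{-1}\cL_tR\|_\infty+\|\cD_tR\|_\infty+\e^{-3/2}\sum_i\sup_x\Big\|\int R\varphi_i\dd v\Big\|_{L^2(\O\cap B(x,N\e))}.
\]
\end{lemma}

\begin{proof}
Let $X=\|R\|_\infty$ and $f=\vv^3|R|/\sqrt m$. Let $H$ be $\e X$ plus the first two terms on the right side. Let $t_b(x,v)$ be the backward exit time and $x_b=x-t_bv$. By \eqref{m}, the variation of $m$ along a ray is dominated by the damping. Duhamel's formula and \eqref{Q} therefore give
\begin{equation}\label{duh}
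\begin{gathered}
f(x,v)\lesssim e^{-c\vv t_b/\e}|z[R](x_b)|+I(x,v)+H,\\
I(x,v)=\int_0^{t_b}\frac{e^{-c\vv s/\e}}\e\,\frac{\vv^3|KR|}{\sqrt m}(x-sv,v)\dd s.
\end{gathered}
\end{equation}
Call a quantity \emph{negligible} if, for every $\delta>0$ and all small $\e$, it is bounded by $\delta X+C_\delta(H+Z_\delta)$, where $Z_\delta$ is a sum of the type in the statement.

Fix $N$. For $|v|\le N$, the kernels of $K$ multiplied by $e^{-|u|^2/4T_*}$ form a relatively compact subset of $L^1_u$, by \eqref{grad} and continuity in $(T,v)$. So for each $\delta$ there are finitely many $\varphi_i\in C_c$ with
\begin{equation}\label{net}
|KR(x,v)|\le\delta X+\sum_i\Big|\int R(x,u)\varphi_i(u)\dd u\Big|\qquad(|v|\le N).
\end{equation}
In $\int_{|v|\le N}I\dd v$, the times $s<\delta\e$ and $s>\e/\delta$ contribute at most $C_N\delta X$. For the other times use \eqref{net}, the change of variable $v\mapsto x-sv$, whose Jacobian is at least $(\delta\e)^3$, and Cauchy--Schwarz. It follows that $\sup_x\int_{|v|\le N}I\dd v$ is negligible for each $N$.

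On the wall, the velocities with $|v|>N$ or $|v_n|<1/N$ contribute $O(X/N)$ to $z[R]$. The other outgoing velocities have $t_b\ge cN^{-3}$, by the interior ball condition. Hence $\sup|z[R]|$ is negligible. By \eqref{duh}, so is $\sup_x\int_{|v|\le N}f\dd v$ for each $N$.

Now use \eqref{net} for $|v|\le N$ and \eqref{K} for $|v|>N$. This shows that $\|\vv^{-1}KR\|_\infty$ is negligible, and hence so is $\sup I$. By \eqref{duh}, $X$ itself is negligible. Take $\delta=1/2$ and $\e$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Let $\bar\theta\in H^1_0$ solve $\bar\theta-\e^2\Delta\bar\theta=\theta$. It minimizes $\|\nabla\bar\theta\|^2+\e^{-2}\|\theta-\bar\theta\|^2$. Hence
\begin{equation}\label{split}
R=\bar R+\check R,\quad \bar R=\bar\theta M_T,\qquad \|\bar\theta\|_{L^6}+\e^{-1}\|\check R\|_+\lesssim\cE+J.
\end{equation}
The last term in Lemma \ref{lem:inf} is therefore $O(\e^{-1/2}(\cE+J))$. Together with Lemma \ref{lem:apriori}, this proves the estimate and uniqueness.

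For existence, fix $\e$. The operators $(\cL_t,\cD_t)$ are bounded from $\cX$ to the space of data with $\cN_\infty<\infty$, and they depend continuously on $t$. By the averaging lemma \cite{GLPS} and boundedness, the maps $R\mapsto\int R\varphi_i\dd v$ are compact from $\cX$ to $L^2(\O)$. Lemma \ref{lem:inf} then shows that each $(\cL_t,\cD_t)$ has closed range and finite-dimensional kernel. The index is constant along a continuous family of such operators \cite[IV.5]{Kato}, and at $t=0$ the operator is invertible. So $(\cL,\cD)$ is Fredholm of index zero, and so is
\[
(R,b)\in\cX\times\R\ \longmapsto\ \Big(\cL R+bM,\ \cD R,\ \int_\O\sigma\Big).
\]
If the data satisfy the mass balance in the statement, integration over $\O\times\R^3$ forces $b=0$. In particular this map is injective, by the uniqueness just proved. It is therefore onto, and the solution has $b=0$.
\end{proof}

\section{The nonlinear problem}\label{sec:non}

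The function $F=F_a+R$ solves \eqref{BE} exactly when
\begin{equation}\label{NL}
\cL R=S_a+\e^{-1}Q(R,R),\qquad \cD R=h_a,\qquad \int_\O\sigma=0.
\end{equation}
Both $(S_a,h_a)$ and $(\e^{-1}Q(R,R'),0)$ satisfy the mass balance in Proposition \ref{prop:lin}, because $Q$ and diffuse reflection conserve mass.

\subsection{Estimates of the source terms}

\begin{lemma}\label{lem:src}
The data $(S_a,h_a)$ satisfy $\cN+\cN_1+\cN_\infty\lesssim\e^{3/2}\ell^{1/2}$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:res} throughout. The term $S^I$ contributes $O(\e^2)$ to $\cN$. In the layer, $\eta\ge\e$ and $d\le\e\eta$. So by \eqref{logs}, $\e\chi s+S'$ and $h_a$ contribute $O(\e^{3/2}\ell^{1/2})$. Since $\alpha\ge\e$, we also have $\|S_a\|_\infty\lesssim1$ and $\|h_a\|_\infty\lesssim\e$, which bounds $\cN_\infty$.

For $\cN_1$, let $\|U\|_{H^2}+\|q\|_{H^1}\le1$. The two bounds on $S^I$ give $\iint S^I\psi=O(\e^4)$. By Taylor's formula along normals, in $L^2(\p\O)$,
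\[
U(y+dn)=d\,a(y)+O(d^{3/2}),\qquad (\nabla U,q)(y+dn)=(\nabla U,q)(y)+O(d^{1/2}).
\]
Therefore
\[
\big|\psi(y+dn,v)-\e\big(q(y)+\Psi_{a(y)}(y,\eta,v)\big)\big|\lesssim r(y,d)\,e_\varrho,\qquad \|r(\cdot,d)\|_{L^2(\p\O)}\lesssim(d+\e)^{3/2}.
\]
The volume element is $\e(1+O(d))\dd\eta\dd S$. By the first bound in \eqref{logs},
\[
\iint(\e\chi s+S')\psi=\e^3\int_{\p\O}\int_0^\infty\!\!\int s\,(q+\Psi_a)+O(\e^{7/2}).
\]
Here the omitted range $0<\eta<\e$ contributes only $O(\e^4\ell)$.

On the wall, $\int v_nG^\delta(q+\Psi_a(0))=0$ by \eqref{pair2}, and $z[G^\delta]=O(\e)$. So \eqref{pair1} gives
\[
\e\int_{\p\O}\int_{v_n>0}v_nh_a(q+\Psi_a(0))=-\e^3\int_{\p\O}\int_{v_n>0}v_nh_2(q+\Psi_a(0))+O(\e^4).
\]
The two terms of order $\e^3$ cancel by \eqref{match}. Hence $\cN_1\lesssim\e^{3/2}$.
\end{proof}

\begin{lemma}\label{lem:bil}
The data $(\e^{-1}Q(R,R'),0)$ satisfy $\cN+\cN_1+\cN_\infty\lesssim\e^{-1}\tn R\,\tn{R'}$.
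\end{lemma}

\begin{proof}
Normalize $\tn R=\tn{R'}=1$ and use \eqref{split}. The maximum principle gives $\|\bar\theta\|_{L^\infty}\le\|\theta\|_{L^\infty}$, so $\|\check R\|_\infty\lesssim\e^{-1/2}$. Interpolating with $\|\check R\|_+\lesssim\e$ shows that $|\check R|_+$ is bounded in $L^6(\O)$. Hence so are $|R|_+$ and $|R'|_+$. By \eqref{Q}, $\cN\lesssim\e^{-1}$ and $\cN_\infty\lesssim\e^{-1/2}$.

Collision invariants do not contribute to $\cI$, so
\[
\e^{-2}\cI(U,q)=\e^{-2}\iint Q(R,R')(\psi_1+\Phi_a).
\]
The function $Q(\bar R,\bar R')$ is radial in $v$, so it is orthogonal to both $\psi_1$ and $\Phi_a$. What remains is $Q(\check R,R')+Q(\bar R,\check R')$. By \eqref{Q} and H\"older's inequality with exponents $2,6,3$, its contribution is at most $C\e^{-1}\|\nabla U\|_{L^3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\

\textbf{Step 1: existence and local uniqueness.} Let $\mathcal T(R)$ be the solution of \eqref{LP} with the data of \eqref{NL}. Proposition \ref{prop:lin} and Lemmas \ref{lem:src} and \ref{lem:bil} give
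\[
\tn{\mathcal T(R)}\le C\e^{3/2}\ell^{1/2}+C\e^{-1}\tn R^2,\qquad \tn{\mathcal T(R)-\mathcal T(R')}\le C\e^{-1}\tn{R+R'}\,\tn{R-R'}.
\]
So for a small fixed $c_0>0$ and all small $\e$, $\mathcal T$ is a contraction of the ball
\begin{equation}\label{ball}
\tn{F-F_a}=\tn R\le c_0\e.
\end{equation}
The iterates converge in $\cX$ by the equation. The fixed point satisfies $\tn R\lesssim\e^{3/2}\ell^{1/2}$. Set $F^\e=F_a+R$.

\textbf{Step 2: the expansion.} We have
\[
\|R\|_\infty\lesssim\e\ell^{1/2},\qquad \|R\|_+\lesssim\e^{3/2}\ell^{1/2},\qquad \e^{-1}\|j\|\lesssim\e^{3/2}\ell^{1/2}.
\]
Together with \eqref{m} and $\|\e F^K\|_+\lesssim\e^{3/2}$, the first two bounds give \eqref{res1} and \eqref{res2}. Next,
\[
\e^{-1}\int vF_a\dd v=j_0+\e j_1+\chi\,j^K(y,d/\e+\e).
\]
By \eqref{layer} and \eqref{logs}, $|\p_\eta j^K|\lesssim e^{-c\eta}\log(2+1/\eta)$. Removing the shift in $\eta$ therefore costs $O(\e^{3/2})$ in $L^2(\O)$. This gives \eqref{res3}.

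\textbf{Step 3: nonnegativity.} Write $F^\e=F_+-F_-$. Since $\|F^\e-M\|_\infty\to0$, the following hold for small $\e$:
\begin{itemize}
\item the collision frequency of $F^\e$ is at least $c\vv$;
\item $z[F^\e]>0$, so the incoming values are positive;
\item $F_-=0$ for $|v|\le N$, where $N$ is any fixed number.
\end{itemize}
Moreover $Q^+(F^\e,F^\e)\ge-2Q^+(F_+,F_-)$, and $F_+\le M+|F^\e-M|$. Duhamel's formula, with \eqref{m}, \eqref{Q} and \eqref{K}, gives
\[
\frac{\vv^3F_-}{\sqrt m}\le C\big(\vv^{-2}+\|F^\e-M\|_\infty\big)\|F_-\|_\infty.
\]
Only $|v|>N$ matters on the left. Taking $N$ large and then $\e$ small, we get $\|F_-\|_\infty\le\frac12\|F_-\|_\infty$. Hence $F^\e\ge0$, and the proof is complete. \qed

\end{document}
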